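\documentclass[onecolumn,pre]{revtex4}

\usepackage{amsmath,amssymb}

\begin{document}

\renewcommand{\d}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\defn}{\textit}
\newcommand{\eref}[1]{(\ref{#1})}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Accuracy of the two-thirds law for optimal facility location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When $p$ facilities are sited so as to minimize the mean distance from a
person to the closest one, their density approaches a multiple of the
two-thirds power of the population density. We ask how accurately this law
is obeyed. For any smooth positive population density on a planar region
with Lipschitz boundary, we prove that the number of optimal facilities in
any convex area differs from the prediction by $O(\sqrt p\,\log^5p)$. We
also prove that the region can be cut into $p$ districts of exactly equal
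predicted share, each lying within $O(p^{-1/2}\log^5p)$ of its own facility.
The second bound is optimal apart from the logarithm. It implies that, on a
cartogram equalizing the two-thirds power of the density, every facility is
within $O(\log^5p)$ lattice spacings of its own site of a perfect triangular
lattice. The proof treats the facilities as a crystal with defects, into
which rows can be inserted or from which they can be deleted. It applies to
any positive power of the distance, and hence also to planar vector
quantization.
\end{abstract}
\maketitle

\section{Introduction}

Imagine that a government has built $p$ hospitals, at exactly the sites that
make the average journey to the nearest hospital as short as possible. How
many of them will we find in a given province? The classical answer is that
the number per unit area is proportional to $\rho^{2/3}$, where $\rho$ is
the population density. Gastner and Newman~\cite{GN} obtained this law from
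an approximate argument due to Gusein-Zade~\cite{GZ} and tested it
numerically. They also noticed that optimal facilities look remarkably
regular on a map that equalizes~$\rho^{2/3}$. But the law describes only a
limit. It does not say how many hospitals a province may gain or lose
relative to its share, or how small a province can be before the law stops
applying.

One might expect the errors to be large. The mean distance responds only
quadratically to a misallocation of facilities, while the irregular cells
along the border already affect it at relative order $p^{-1/2}$. Estimates
of the mean distance thus leave room for relative errors of order $p^{-1/4}$
in the density, or $p^{3/4}$ hospitals in a province of fixed size.

We show here that the errors are far smaller. Up to logarithms, the error in
a province is no larger than the number of facilities along its edge. The
reason is that optimal facilities form a crystal, in which a whole row can
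be added or removed at only a logarithmic cost in distortion. In the last
part of the paper we use this result to prove a quantitative form of a
conjecture of Bunge~\cite{Bunge} on map projections.

\section{Error in the density of facilities}
\label{statement}

Let $A$ be a bounded, connected, open region of the plane with Lipschitz
boundary. Let $\rho$ be positive and twice continuously differentiable on a
neighborhood of its closure, and fix $\alpha>0$. A set
$X=\{x_1,\ldots,x_p\}$ of points in the plane is \defn{optimal} if it
minimizes
\begin{equation}
f(X)=\int_A\rho(y)\,d_X(y)^\alpha\>\d^2y,\qquad d_X(y)=\min_i|y-x_i|.
\end{equation}
The case $\alpha=1$ is the $p$-median problem of Ref.~\cite{GN}, and
$\alpha=2$ is the usual problem of vector quantization. We write $V_i$ for
the Voronoi cell of $x_i$, and set $s(y)=|V_i\cap A|$ for $y\in V_i$. The
law in question says that the facility density $1/s$ is close to
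\begin{equation}
D(y)=p\,\frac{\rho(y)^{2/(2+\alpha)}}{\int_A\rho^{2/(2+\alpha)}}.
\end{equation}

A good deal is known rigorously. The leading behavior of $\min f$ goes back
to Fejes T\'oth and Zador~\cite{FT,Zador}, and the distribution of optimal
facilities converges weakly to $D/p$~\cite{Bucklew,GL,BJR,Gruber04}.
Individual cells have the predicted size to within constant
factors~\cite{Gruber04,GLP}, and most are nearly regular
hexagons~\cite{GFT,Gruber01}. For uniform densities there are quantitative
stability estimates for this and related problems~\cite{BPT,BC}, and bounds
on the number of defects and the variance of cell areas on a
torus~\cite{TCL}. Reference~\cite{AI} gives a recent survey. We know of no
published rate for the convergence to~$D$ in the plane. We will prove the
following.

\medskip\noindent\textbf{Theorem.}
\textit{There are constants $C$ and $p_0$, depending only on $A$, $\rho$,
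and $\alpha$, such that every optimal set of $p\ge p_0$ facilities has the
following properties.}

\textit{(i) For every function $\phi$ in the Sobolev space $W^{1,1}(A)$,}
\begin{equation}
\biggl|\int_A\phi\,\Bigl(\frac1s-D\Bigr)\biggr|
\le C\sqrt p\,(\log p)^5\int_A|\nabla\phi|.
\label{main}
\end{equation}

\textit{(ii) For every bounded convex set $G$,}
\begin{equation}
\biggl||X\cap G|-\int_{G\cap A}D\biggr|
\le C\bigl(1+\sqrt p\,\operatorname{diam}G\bigr)(\log p)^5.
\label{count}
\end{equation}

\textit{(iii) The region $A$ can be divided into measurable districts
$A_1,\ldots,A_p$ such that, for every $i$,}
\begin{equation}
\int_{A_i}D=1,\qquad
\sup_{y\in A_i}|y-x_i|\le C\,\frac{(\log p)^5}{\sqrt p}.
\label{district}
\end{equation}

Part~(iii) bounds the $\infty$-Wasserstein distance between the facilities
and their limiting distribution. The power of $p$ is optimal, even if the
supremum is replaced by an average: a district has area of order $1/p$, so
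half of it lies at a distance at least of order $p^{-1/2}$ from any given
point.

Several of our tools have precedents. The cell inequality of
Sec.~\ref{hex} is a quantitative form of Fejes T\'oth's moment
theorem~\cite{FT,GFT}, and we use it in the manner of Refs.~\cite{BPT,BC}.
Section~\ref{orient} is an elementary substitute for rigidity estimates for
crystals with dislocations~\cite{MSZ}. Inserting a row is Volterra's
construction of a pair of edge dislocations~\cite{HL}. Localizing an energy
bound by cutting and pasting is also standard~\cite{ACO}. What is new is the
use of rows, in a minimizer whose defects are unknown, to control the
density.

\section{Departures from the hexagonal pattern}
\label{hex}

\subsection{Units and spacing}

Let $R=\sqrt p$ and $L=\log p$, with $p$ large. We magnify the plane by the
factor~$R$, keeping the names $A$, $D$, and $s$. Then $D$ is of order~1 and
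$\int_AD=p$. We identify the plane with~$\mathbb C$. Constants, including
those implied by $\lesssim$ and $O(\cdot)$, depend only on the original $A$,
$\rho$, and~$\alpha$.

We use three consequences of the Lipschitz condition. A disk of radius
$t\lesssim R$ centered in $\bar A$ contains an area $\gtrsim t^2$ of~$A$.
The part of $\partial A$ in a disk of radius $t\ge1$ can be covered by
$O(t)$ unit disks. And each component of $\partial A$ has diameter
$\gtrsim R$.

Define $\ell(y)$ by $a_0\ell^2D=1$, where $a_0=3\sqrt3/2$, so that $\ell$ is
the circumradius of a regular hexagon of the predicted area. We extend
$\ell$ to the plane so that it is of order~1, with
$|\nabla\ell|\lesssim R^{-1}$ and $|\nabla^2\ell|\lesssim R^{-2}$. The
objective function is proportional to $\int_A\ell^{-2-\alpha}d_X^\alpha$.
Keeping $\ell$ fixed, we will consider its minimizers among sets of $N$
points, for all $N$ between $p/2$ and~$2p$.

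Call a finite set \defn{regular} if its points are at least $c_0$ apart and
within $C_0$ of~$A$, and every point of $A$ is within $C_0$ of the set. For
suitable constants all these minimizers are regular, and their cells satisfy
$|V_i\cap A|\gtrsim1$. This is essentially known~\cite{Gruber04,GLP}, but
the argument is short.

Let $d=\max_{\bar A}d_X$, let $d_i$ be the distance from $x_i$ to its
nearest neighbor, and let $\Delta_i$ be the increase of the objective when
$x_i$ is deleted. A new facility at the worst-served point lowers the
objective by $\gtrsim d^{2+\alpha}$, whether or not $x_i$ is present. Hence
$\Delta_i\gtrsim d^{2+\alpha}$ for every~$i$. On the other hand,
$\Delta_i\lesssim\int_{V_i\cap A}(d_X^\alpha+d_i^\alpha)$. The facilities
lie in the convex hull of~$\bar A$, and comparison with a square grid gives
$\int_Ad_X^\alpha\lesssim N$. So for most $i$ the quantities $d_i$,
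$|V_i\cap A|$, and $\int_{V_i\cap A}d_X^\alpha$ are all $O(1)$, and
therefore $d\lesssim1$. Counting area gives $d\gtrsim1$, so that
$\Delta_i\gtrsim1$ for all~$i$. Thus every cell meets~$A$, and
$d_i\lesssim1$ because $A$ is connected. Finally,
$\Delta_i\lesssim|V_i\cap A|\,d_i^{\min(\alpha,1)}$ bounds both $d_i$ and
$|V_i\cap A|$ from below.

\subsection{The cost of a single cell}

Put
\begin{equation}
w(t)=t^\alpha-\lambda,\qquad
\lambda=\int_0^1\Bigl(\frac{3+t^2}{4}\Bigr)^{\alpha/2}\d t,\qquad
\mu=\frac{\alpha\lambda a_0}{2+\alpha}.
\end{equation}
For a convex polygon $V$ with $n$ sides and the origin in its interior,
define
\begin{equation}
\Phi(V)=\mu+\int_Vw(|y|)\>\d^2y.
\end{equation}
A \defn{standard hexagon} is a regular hexagon of circumradius~1 centered at
the origin. The constants are chosen so that $w$ has mean zero along its
edges and $\Phi$ vanishes on it. If $V$ is a hexagon, let $e(V)$ be the
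distance from its list of vertices to that of the closest standard hexagon,
capped at~1. Otherwise let $e(V)=1$. We claim that, for positive constants
$K_0$ and~$c$,
\begin{equation}
\Phi(V)\ge K_0(6-n)+c\,e(V)^2.
\label{cell}
\end{equation}

To prove this, let $H(t)=\int_t^1w(t')\,t'\,\d t'$. Describe each edge by
the distance $h$ of its line from the origin and the angles
$\theta^-<\theta^+$ of its ends, measured from the perpendicular. In polar
coordinates,
\begin{equation}
\int_Vw=2\pi H(0)-\sum_{\rm edges}J,\qquad
J=\int_{\theta^-}^{\theta^+}H(h\sec\theta)\>\d\theta.
\label{polar}
\end{equation}
The function $H$ first increases and then decreases, with a simple zero at
$t=1$. At $h_0=\sqrt3/2$ we have
$H(h_0)=\int_0^{1/2}w(\sqrt{h_0^2+t^2})\,t\,\d t>0$, because the first
factor is increasing and has mean zero. Thus, for $t>0$, $H$ is positive
precisely on an interval $(t_0,1)$ with $0\le t_0<h_0$.

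Now $J\le K(h)=\int_{-\pi/2}^{\pi/2}\max[H(h\sec\theta),0]\,\d\theta$. For
$h\ge1$ this bound is zero. For $h\le t_0$ it equals
$2\int_{t_0}^1H(t)\,h\,t^{-1}(t^2-h^2)^{-1/2}\,\d t$, which increases
with~$h$. For $t_0<h<1$ it is the integral of $w$ over the part of the unit
disk beyond a chord at distance~$h$, so that
\begin{equation}
K'(h)=-2\sqrt{1-h^2}\int_0^1w\Bigl(\sqrt{h^2+t^2(1-h^2)}\Bigr)\,\d t.
\end{equation}
The last integral vanishes at $h_0$ and has a positive derivative in~$h$.
Hence $K$ has a unique maximum $K_0>0$ at $h_0$, and $K''(h_0)<0$. For $h$
near $h_0$, the integrand of $J$ is positive between simple zeros at
$\pm\arccos h$ and negative outside them. It follows that
\begin{equation}
K_0-J\gtrsim\min\bigl[1,\,(h-h_0)^2+(\theta^+-\tfrac\pi6)^2
+(\theta^-+\tfrac\pi6)^2\bigr].
\label{edge}
\end{equation}
Applying Eq.~\eref{polar} to a standard hexagon gives $2\pi H(0)-6K_0=-\mu$,
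and so $\Phi(V)=K_0(6-n)+\sum(K_0-J)$. If the right-hand sides of
Eq.~\eref{edge} have a small sum, then every edge subtends an angle close to
$\pi/3$. In that case $n=6$, and $e(V)^2$ is at most a constant times that
sum. This proves Eq.~\eref{cell}.

Near a standard hexagon, $\Phi$ is a smooth function of the vertices, and by
Eq.~\eref{cell} it has a minimum there. Therefore
\begin{equation}
\Phi=O(e^2),\qquad\nabla\Phi=O(e).
\label{smooth}
\end{equation}

\subsection{The excess cost}

For a given number of points, minimizing $f$ is the same as minimizing
\begin{equation}
F(X)=\int_AW(y,d_X(y))\>\d^2y+\mu|X|,\qquad
W(y,t)=\ell(y)^{-2}\,w\bigl(t/\ell(y)\bigr).
\end{equation}
Let $Q(N)$ be the minimum of $F$ over sets of $N$ points. For a disk $B$,
let $F_B$ be defined like $F$, with $A\cap B$ and $X\cap B$ in place of $A$
and~$X$.

Let $X$ be regular. A cell is \defn{inner} if its facility is at least
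$3C_0$ from the complement of~$A$. An inner cell is a polygon inside $A$
with bounded diameter and a bounded number of sides. We write $\Phi_i$ and
$e_i$ for the values of $\Phi$ and $e$ on $(V_i-x_i)/\ell(x_i)$. The cell
then contributes $\Phi_i+O(1/R)$ to~$F$. For the other cells we put $e_i=1$,
and for all cells we define
\begin{equation}
q_i=e_i^2+1/R.
\end{equation}

If $B$ has radius $t$ with $1\le t\lesssim R$, and $\sum_B$ runs over the
facilities in~$B$, then
\begin{equation}
c\sum_Bq_i-Ct\le F_B(X)\le C\sum_Bq_i+Ct.
\label{energy}
\end{equation}
Indeed, only $O(t)$ of the cells involved meet $\partial B$ or fail to be
inner, and each contributes $O(1)$. The terms $1/R$ add up to $O(t)$. The
upper bound now follows from Eq.~\eref{smooth}. For the lower bound we sum
Eq.~\eref{cell}, writing $6-n$ as the sum of $2-3\theta/\pi$ over the
interior angles $\theta$ of the cell. At a vertex where $k\ge3$ cells meet,
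all of them included in the sum, these terms total $2k-6\ge0$. There are
$O(t)$ other vertices.

Since $|\int_{V_i\cap A}D-1|\lesssim\sqrt{q_i}$, the Cauchy--Schwarz
inequality also gives
\begin{equation}
\biggl||X\cap B|-\int_{A\cap B}D\biggr|
\lesssim t+t\Bigl(\sum_Bq_i\Bigr)^{1/2}.
\label{crude}
\end{equation}

\subsection{A trial configuration}

Next we construct a regular set $X^0$ such that, for every disk of radius
$t$ with $1\le t\lesssim R$,
\begin{equation}
\sum_Bq_i(X^0)\lesssim tL.
\label{trial}
\end{equation}
Let $\Lambda$ be a triangular lattice whose cell at the origin is a standard
hexagon. Cover the plane by a square grid of mesh $\sqrt R$. For each side
$[a,a']$ of the grid, choose a vector $b\in\Lambda$ closest to
$(a'-a)/\ell(a)$, and set $\Theta(a+t(a'-a))=tb$ for $0\le t\le1$. This
defines a continuous map from the grid lines to the torus
$\mathbb C/\Lambda$.

On the boundary of a square with center~$o$, the difference
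$\Theta(y)-(y-o)/\ell(o)$ has tangential derivative $O(R^{-1/2})$. We extend
$\Theta$ to the square minus its center by making this difference constant
along rays from~$o$. The extension is locally Lipschitz, and
\begin{equation}
|\nabla\Theta(y)-\ell(y)^{-1}I|\lesssim1/|y-o|.
\end{equation}
On a disk of bounded radius at a large distance $d$ from all centers,
$\Theta$ therefore lifts to a similarity plus a map with Lipschitz constant
$O(1/d)$. There the set $\Theta^{-1}(0)$ is a perturbed triangular lattice,
whose cells have $e_i=O(1/d)$.

Let $X^0$ consist of the points of $\Theta^{-1}(0)$ that are within $C_0$ of
$A$ and farther than a large constant from all centers. This set is regular
for suitable $c_0$ and~$C_0$. The inner cells in each square contribute
$O(L)$ to $\sum q_i$, and a disk of radius $t$ meets $O(1+t^2/R)$ squares
and contains $O(t)$ other facilities. This proves Eq.~\eref{trial}.

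\section{Orientation of the cells}
\label{orient}

To insert a row we must know that the rows are reasonably straight. For a
regular set, define the \defn{load} of cell $j$ to be
\begin{equation}
m_j=L\sum_i\frac{q_i}{(1+|x_i-x_j|)^2}.
\end{equation}
If $|x_i-x_j|=O(1)$, then $q_i\lesssim m_j$ and $m_i\lesssim m_j$. Moreover,
\begin{equation}
\sum_jm_j\lesssim L^2\sum_iq_i,\qquad
m_j\gtrsim\frac{L^2}{R},\qquad
m_j\gtrsim\frac1{1+\dist(x_j,\partial A)}.
\label{load}
\end{equation}
The first two bounds hold because $\sum_i(1+|x_i-x_j|)^{-2}$ is of
order~$L$. For the third, let $t=1+\dist(x_j,\partial A)$, and note that
$\gtrsim t$ facilities within distance $O(t)$ of $x_j$ have cells that are
not inner.

Call a cell \defn{good} if $e_i$ is below a small fixed constant. We claim
that there is a complex function $g$ with the following property. If cell
$j$ is good, $z$ is any of its edge vectors, and cell $k$ is adjacent to it,
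then
\begin{equation}
z^6=g(x_j)+O\bigl(\sqrt{m_j}\bigr),\qquad|g(x_k)-g(x_j)|\lesssim m_j.
\label{rigid}
\end{equation}

For an edge $E$ with edge vector $z_E$, let $\psi_E=z_E^6$ if $E$ belongs to
at least one good cell, and $\psi_E=0$ otherwise. This does not depend on
the direction of~$E$. For a good cell let $\psi_i$ be any one of its six
values~$\psi_E$, and for other cells let $\psi_i=0$. Traversing each cell
counterclockwise, put $\omega_i=\sum_{E\subset\partial V_i}\psi_Ez_E$, where
edges with $\psi_E=0$ are omitted. Then
\begin{equation}
\omega_i=O(e_i^2).
\end{equation}
This is trivial unless the cell is good. The edge vectors of a good cell
have the form $z\,{\rm e}^{\ii k\pi/3}(1+\epsilon_k)$ for $k=0,\ldots,5$,
with $\epsilon_k=O(e_i)$. They sum to zero, so that
$\sum{\rm e}^{\ii k\pi/3}\epsilon_k=0$. The terms of order zero and one in
$\omega_i=z^7\sum{\rm e}^{\ii k\pi/3}(1+\epsilon_k)^7$ therefore vanish.

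Now let $\zeta$ be a Lipschitz function, and let $\Lip_i\zeta$ be its
Lipschitz constant on the disk of radius $2C_0$ about~$x_i$. For every cell,
\begin{equation}
2\ii\,\psi_i\int_{V_i}\bar\partial\zeta
=\sum_{E\subset\partial V_i}\psi_E\int_E\bigl[\zeta-\zeta(x_i)\bigr]\d z
+O(e_i\Lip_i\zeta).
\end{equation}
For a good cell this is Green's formula together with
$\psi_E=\psi_i+O(e_i)$. For any other cell the left-hand side is zero and
the sum is $O(\Lip_i\zeta)$. When we sum over cells, the terms
$\psi_E\int_E\zeta\,\d z$ cancel in pairs.

We choose $\zeta(y)=\kappa(y-x_j)$, where
$\kappa(z)=\bar z/\max(|z|,c_0/2)^2$. Then $\bar\partial\zeta$ is supported
in $V_j$ and has integral~$\pi$, while
$\Lip_i\zeta\lesssim(1+|x_i-x_j|)^{-2}$. Hence
\begin{equation}
2\pi\ii\,\psi_j=-\sum_i\omega_i\,\kappa(x_i-x_j)
+O\biggl(\sum_i\frac{e_i}{(1+|x_i-x_j|)^2}\biggr).
\end{equation}
By the Cauchy--Schwarz inequality the error is $O(\sqrt{m_j})$. Both parts
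of Eq.~\eref{rigid} follow on taking
$g(y)=-(2\pi\ii)^{-1}\sum_i\omega_i\,\kappa(x_i-y)$.

\section{Inserting and deleting rows}
\label{rows}

\subsection{Rows and their stresses}

An \defn{oriented cell} is a good cell with one edge designated as its
front. We number its vertices $v_0,\ldots,v_5$ counterclockwise, with front
$v_0v_1$. If the front faces east, then $v_1,v_2,v_3$ are the upper vertices
and $v_4,v_5,v_0$ the lower ones. We put $b=v_2-v_4$, and define the
\defn{stress} of the oriented cell to be
\begin{equation}
\sigma=-\,b\cdot(\nabla_{v_4}+\nabla_{v_5}+\nabla_{v_0})\,\Phi_i,
\end{equation}
where the dot is the real scalar product and the scale $\ell(x_i)$ is held
fixed.

The stresses measure the error in the density. Summing over the six
orientations of a good cell, we have
\begin{equation}
\sum_{\rm orientations}\sigma=c_*\biggl(\int_{V_i}D-1\biggr)+O(q_i),\qquad
c_*=3\alpha\lambda a_0.
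\label{pressure}
\end{equation}
To see this, note that each vertex $v$ plays the roles of $v_4$, $v_5$, and
$v_0$ once each. Up to $O(e_i)$, the corresponding vectors $b$ are
$\sqrt3\,(v-x_i)$ rotated through $-150^\circ$, $-210^\circ$, and
$-270^\circ$. Their sum is $(-3+\ii\sqrt3)(v-x_i)$. Now $\nabla\Phi_i=O(e_i)$,
and $\Phi_i$ is invariant under rotations about~$x_i$. So up to $O(e_i^2)$
the left-hand side of Eq.~\eref{pressure} is three times the derivative of
$\Phi_i$ under dilation about~$x_i$. For a rescaled cell $V$ this derivative
is $(2+\alpha)\Phi(V)+\alpha\lambda(|V|-a_0)$, and here
$|V|=a_0D(x_i)|V_i|$. This gives Eq.~\eref{pressure}.

The \defn{successor} of an oriented cell is the cell across its front, if
that cell is good, oriented so that the shared edge is $v_3v_4$. A
\defn{row} $\gamma$ of length $n$ is a sequence of oriented cells
$V_1,\ldots,V_n$, each the successor of the one before, such that
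\begin{equation}
\sum_{j=1}^nm_j\le\epsilon.
\end{equation}
Here $\epsilon$ is a sufficiently small constant. The constants in this
section do not depend on it, and after this section we regard it as fixed.
We write $S(\gamma)=\sum_j\sigma_j$.

By Eq.~\eref{load}, a row has length $n\lesssim R/L^2$, and its distance
from $\partial A$ is $\gtrsim n/\epsilon$. All cells near it are good.

A row is also nearly straight. The front edge vector $z$ of $V_j$ satisfies
$b_j=\sqrt3\,{\rm e}^{-\ii\pi/6}z+O(e_j)$, and hence $b_j^6=-27z^6+O(e_j)$.
Since consecutive cells share an edge, $b_{j+1}-b_j=O(e_j+e_{j+1})$. By
Eq.~\eref{rigid}, all the numbers $b_j^6$ and $-27g(x_j)$ are within
$O(\sqrt\epsilon)$ of $b_1^6$. The $b_j$ cannot jump between branches of the
sixth root, so $b_j=b_1+O(\sqrt\epsilon)$. Let $\beta_j$ be the sixth root
of $-27g(x_j)$ on the same branch, and let $\beta_0=0$. Then
Eq.~\eref{rigid} gives
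\begin{equation}
\sum_{j=1}^n|b_j-\beta_j|^2\lesssim1,\qquad
\sum_{j=1}^n|\beta_j-\beta_{j-1}|\lesssim1.
\label{beta}
\end{equation}
All cells of the row are close to translates of a single regular hexagon.
After a rotation, the row runs eastward between two zigzag graphs.

Our goal in the rest of this section is the following pair of inequalities.
If $X$ is a minimizer with $N$ points and $\gamma$ is one of its rows, of
length~$n$, then
\begin{equation}
Q(N-n)\le Q(N)+S(\gamma)+CL,\qquad Q(N+n)\le Q(N)-S(\gamma)+CL.
\label{surgery}
\end{equation}

\subsection{Moving the cells}

Divide each inner cell into triangles $T$, each having the facility $x$ as
apex and an edge of the cell as base. We call the corners of these triangles
\defn{nodes}. For any such triangle, possibly after its nodes have been
moved, let $\tau(T)=\pm\int_TW(y,|y-x|)\,\d^2y$, with the sign given by its
orientation.

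Suppose we replace these triangles by another collection of oriented
triangles $T'$ of bounded diameter, having the same total oriented boundary.
Their signed indicator functions then add up, almost everywhere, to the
indicator function of the union of the inner cells. Let $X'$ consist of the
new apexes and the facilities of the cells that are not inner. On a
positively oriented triangle, $d_{X'}$ is at most the distance to the apex.
A negatively oriented triangle causes an error $O(1)$. Outside the inner
cells we have $d_{X'}\le d_X$ on~$A$. Hence, if $X'$ has $N'$ points,
\begin{equation}
Q(N')-Q(N)\le\sum\tau(T')-\sum\tau(T)+\mu(N'-N)+C\,N_-,
\label{compare}
\end{equation}
where $N_-$ is the number of negatively oriented triangles. Coincident
apexes may be counted separately, since adding arbitrary points to $X'$ does
not increase~$d_{X'}$.

Let $T'$ arise from $T$ by a bounded displacement $u$ of its nodes. We
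interpolate $u$ affinely on~$T$, with gradient~$G_T$. Then
\begin{equation}
\tau(T')=\int_TW\bigl(y+u,|(I+G_T)(y-x)|\bigr)\det(I+G_T)\>\d^2y
=\tau(T)+\tau'_T(u)+O\bigl(|G_T|^2+R^{-2}\max|u|^2\bigr),
\label{taylor}
\end{equation}
where $\tau'_T$ is linear in~$u$. For $|G_T|\le\frac12$ this is Taylor's
formula, using the bounds on $\nabla\ell$ and $\nabla^2\ell$. For larger
$G_T$ it holds because $\tau(T)$ and $\tau(T')$ are bounded and
$\tau_T'(u)=O(|G_T|+R^{-1}\max|u|)$. Orientation can be reversed only in the
latter case, so $N_-\lesssim\sum|G_T|^2$.

Write $\tau_i$ and $\tau_i'$ for the sums over the triangles of cell~$i$.
Applying Eq.~\eref{compare} to arbitrarily small positive and negative
multiples of~$u$, we obtain the equilibrium condition
\begin{equation}
\sum_i\tau_i'(u)=0.
\label{equil}
\end{equation}
It holds for every function $u$ on the nodes that vanishes on the boundary
of the union of the inner cells.

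We note also that if the nodal values come from a Lipschitz function~$U$,
then $|G_T|\lesssim\Lip_iU$ on the triangles of cell~$i$. This is true even
if the base of $T$ is very short, because $T$ has height at least $c_0/2$
and bounded diameter.

\subsection{The displacement field}

Let $\xi=\operatorname{Re}y$ and $\xi_j=\operatorname{Re}x_j$. Let $\eta(y)$
be the vertical distance from $y$ to the polygonal line through
$x_1,\ldots,x_n$, continued horizontally at both ends. Define $\chi_j$ by
truncating
\begin{equation}
\frac{\min(\xi-\xi_j,\,\xi_n-\xi)-4C_0}{1+\eta}-1
\end{equation}
to the interval $[0,1]$. This function is supported within distance $O(n)$
of the row, and
\begin{equation}
|\nabla\chi_j(y)|\lesssim(1+|y-x_j|)^{-1}+(1+|y-x_n|)^{-1}.
\end{equation}
Hence $\sum_i(\Lip_i\chi_j)^2\lesssim L$. On the cell $V_k$ of the row,
$\chi_j$ equals 0 if $k<j$ and 1 if $k\ge j$, with the exception of $O(1)$
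values of~$k$. Now put
\begin{equation}
U=\sum_{j=1}^n(\beta_j-\beta_{j-1})\chi_j,\qquad
\delta_k=e_k+\sup_{V_k}|U-b_k|.
\end{equation}
Equation~\eref{beta} and Minkowski's inequality give
\begin{equation}
|U|\lesssim1,\qquad\sum_i(\Lip_iU)^2\lesssim L,\qquad
\sum_{k=1}^n\delta_k^2\lesssim1.
\label{field}
\end{equation}
The support of $U$ stays clear of the ends of the row. Any other cell that
meets it lies entirely above or entirely below the row.

We pair the lower and upper vertices of the row by setting
\begin{equation}
z^-_{2j-1}=v_4(j),\quad z^+_{2j-1}=v_2(j),\qquad
z^-_{2j}=v_5(j),\quad z^+_{2j}=v_1(j).
\end{equation}
Both pairs in cell $j$ have $z^+-z^-=b_j+O(e_j)$. The boundary of the row
passes in turn through
\begin{equation}
v_3(1),\ z_1^-,\ldots,z_{2n}^-,\ v_0(n),\ z_{2n}^+,\ldots,z_1^+.
\label{boundary}
\end{equation}
Define $u$ on the nodes as follows. At $z_k^+$ it equals $z_k^+-z_k^-$. At
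the facilities of the row, and at all other nodes above the row, it
equals~$U$. Elsewhere it is zero. On the nodes of the row, define also
$\bar u$, which equals $u$ except that $\bar u(z_k^-)=z_k^+-z_k^-$. For
small $\epsilon$, all the nodes moved are far from~$\partial A$.

On each cell outside the row, $u$ agrees either with $U$ or with zero,
except for corrections at the nodes~$z_k^+$. On the row, $\bar u$ agrees
with $U$ except for corrections at the nodes~$z_k^\pm$. The corrections at
the two pairs of cell $j$ are $O(\delta_j)$. They affect only good cells,
whose triangles are nearly equilateral. Therefore, by Eq.~\eref{field},
\begin{equation}
\sum_T|G_T|^2\lesssim L,
\label{quadratic}
\end{equation}
both for $u$ outside the row and for $\bar u$ on the row.

On a cell of the row, $\tau_j+\mu=O(q_j)$, and for bounded displacements
$\tau_j'$ differs from the derivative of $\Phi_j$ by $O(1/R)$. Put
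$\hat\delta_j=\delta_{j-1}+\delta_j+\delta_{j+1}$, omitting undefined terms.
Up to errors $O(\hat\delta_j)$, the function $u$ equals $b_j$ at the
facility and the upper vertices, and zero at the lower vertices. To the same
accuracy, $\bar u-u$ equals $b_j$ at the lower vertices and zero at the
other nodes. (This includes the end cells, where $\delta_j\gtrsim1$.) Since
$\Phi_j$ is invariant under translation of all its nodes and has gradient
$O(e_j)$, the errors contribute $O(\sum e_j\hat\delta_j+n/R)=O(1)$. We find
that
\begin{equation}
\sum_{j=1}^n\tau_j'(u)=S(\gamma)+O(1),\qquad
\sum_{j=1}^n\tau_j'(\bar u-u)=-S(\gamma)+O(1),\qquad
\sum_{j=1}^n|\tau_j+\mu|\lesssim1.
\label{linear}
\end{equation}

\subsection{The two operations}

To delete the row, we discard its triangles and move all the others by~$-u$.
Each $z_k^+$ lands on $z_k^-$. The boundary~\eref{boundary} of the hole
collapses to a path traversed once in each direction, so the total oriented
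boundary is unchanged. By Eqs.~\eref{compare}, \eref{taylor},
and~\eref{quadratic},
\begin{equation}
Q(N-n)-Q(N)\le-\sum_{i\notin\gamma}\tau_i'(u)-\sum_{j\in\gamma}(\tau_j+\mu)
+O(L).
\end{equation}
The equilibrium condition~\eref{equil} turns the first term into
$\sum_{j\in\gamma}\tau_j'(u)$. Equation~\eref{linear} then gives the first
inequality of~\eref{surgery}.

To insert a row, we move all triangles outside the row by~$+u$, leave the
row where it is, and add a second copy of it moved by~$\bar u$. The lower
boundary of the copy coincides with the upper boundary of the original. Its
upper boundary coincides with that of the enlarged hole. Again the total
oriented boundary is unchanged, and
\begin{equation}
Q(N+n)-Q(N)\le\sum_{i\notin\gamma}\tau_i'(u)
+\sum_{j\in\gamma}\bigl[\tau_j+\mu+\tau_j'(\bar u)\bigr]+O(L)
=\sum_{j\in\gamma}\tau_j'(\bar u-u)+O(L).
\end{equation}
With Eq.~\eref{linear}, this gives the second inequality.

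\section{From rows to densities}
\label{density}

\subsection{Dividing the pattern into rows}

Call a cell \defn{calm} if $m_i\le\epsilon/3$. Calm cells and their
neighbors are good, and an oriented cell has at most one predecessor. The
oriented calm cells therefore fall into disjoint maximal chains and cycles.
A chain ends next to a cell that is not calm, so its total load is at least
$c\epsilon$. A cycle has load greater than~$\epsilon$, since a row cannot
close up.

We cut each chain or cycle whenever the accumulated load reaches
$\epsilon/3$, joining any remainder to the previous piece if there is one.
This divides the oriented calm cells into rows with loads between
$c\epsilon$ and~$\epsilon$. The number of these rows, and the number of
cells that are not calm, are both $O(\sum m_i)$.

\subsection{Changing the number of facilities}

We show next that
\begin{equation}
Q(p)\lesssim RL,\qquad
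Q(p)\le Q(N)+C\Bigl(L^2+\frac{L^4}{R}\,|N-p|\Bigr)
\quad\mbox{for }p/2\le N\le2p.
\label{price}
\end{equation}

By Eqs.~\eref{energy} and~\eref{trial}, $F(X^0)\le C_1RL$ for some
constant~$C_1$. Suppose that $N\ne p$ lies in the stated range and that
$Q(N)\le3C_1RL$. Put $k=|N-p|$. For a minimizer with $N$ points,
Eqs.~\eref{energy}, \eref{load}, and~\eref{crude} give
\begin{equation}
\sum q_i\lesssim RL,\qquad\sum m_i\lesssim RL^3,\qquad
k\lesssim R^{3/2}L^{1/2}.
\label{global}
\end{equation}
Divide the pattern into rows as above, and subdivide these so that none is
longer than~$k$. We obtain $O(RL^3+N/k)$ rows, of total length at least~$N$.
Since $\sum_i(\int_{V_i\cap A}D-1)=p-N$, Eq.~\eref{pressure} yields
\begin{equation}
\sum_\gamma S(\gamma)=c_*(p-N)+O(RL^3).
\end{equation}
If $N>p$ we consider deleting each row, and if $N<p$ we consider inserting a
copy of it. In either case the term $c_*(p-N)$ has the favorable sign in
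Eq.~\eref{surgery}. The bounds on the change in $Q$ thus have a sum at most
$C(RL^4+LN/k)$. So some row, of length $n\le k$, takes us to a number $N'$
with
\begin{equation}
|N'-p|=k-n,\qquad Q(N')\le Q(N)+Cn\Bigl(\frac{L^4}{R}+\frac Lk\Bigr).
\end{equation}

We repeat this step, with a fresh minimizer each time, until we reach~$p$.
The ratios $n/k$ add up to at most a harmonic sum, which is $O(L)$. The
total increase in $Q$ is therefore at most $C(L^2+L^4k/R)$, with $k$ its
initial value, and by Eq.~\eref{global} this is $o(R)$. If we begin with
$Q(N)\le2C_1RL$, the hypothesis $Q\le3C_1RL$ consequently holds at every
step.

We may begin at $N=|X^0|$, which is in the stated range by
Eqs.~\eref{crude} and~\eref{trial}. This gives $Q(p)\le2C_1RL$. We may then
begin at any $N$ for which $Q(N)<Q(p)$, and for the remaining $N$ there is
nothing to prove. This establishes Eq.~\eref{price}.

From now on $X$ is an optimal set of $p$ facilities. Combining
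Eq.~\eref{price} with both inequalities~\eref{surgery}, and recalling that
$n\lesssim R/L^2$, we reach the central estimate
\begin{equation}
|S(\gamma)|\lesssim L^2\qquad\mbox{for every row }\gamma.
\label{rowbound}
\end{equation}

\subsection{Local bounds}

For every disk $B$ of radius $t\ge1$,
\begin{equation}
\sum_Bq_i\lesssim tL,\qquad\sum_Bm_i\lesssim tL^3.
\label{local}
\end{equation}
The first bound is trivial for $t\le L$, and for $t\ge R$ it follows from
Eqs.~\eref{energy} and~\eref{price}. For other $t$, let $X'$ consist of the
points of $X$ outside the concentric disk of radius $t-C_0$ and the points
of $X^0$ inside the concentric disk of radius $t+C_0$. Then
$d_{X'}\le d_{X^0}$ on $A\cap B$ and $d_{X'}\le d_X$ on the rest of~$A$, so
that
\begin{equation}
F(X')\le F(X)-F_B(X)+F_B(X^0)+O(t).
\end{equation}
Both $X$ and $X^0$ have $\sum q_i\lesssim RL$. By Eq.~\eref{crude}, $|X'|$
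differs from $p$ by $O(t\sqrt{RL})$. Equation~\eref{price} then gives
$F(X')\ge F(X)-C(L^2+t)$. Hence $F_B(X)\lesssim tL$, and the first bound
follows from Eq.~\eref{energy}.

For the second bound, insert the definition of~$m_i$. Facilities within $2t$
of the center contribute $O(L^2\cdot tL)$. Those at distances between $2^kt$
and $2^{k+1}t$, for $k\ge1$, contribute $O(L\,4^{-k}\cdot2^ktL)$. Summing
over $k$ completes the proof of Eq.~\eref{local}.

At this point Eq.~\eref{crude} would give an error $O(t^{3/2}L^{1/2})$ in
the number of facilities in~$B$, which is the $p^{3/4}$ of the introduction.
The row estimate~\eref{rowbound} lets us do better.

\subsection{The error in the density}

Since $1/s$ and $D$ both integrate to~$p$, we may assume that $\phi$ has
mean zero on~$A$. Let $\phi_i$ and $\bar\phi_i$ be the means of $\phi$ and
$|\phi|$ over $V_i\cap A$. The function $D$ varies by $O(1/R)$ on each cell.
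Also $q_i\le m_i$, and $m_i\gtrsim1$ on cells that are not calm.
Equation~\eref{pressure} therefore gives
\begin{equation}
\int_A\phi\,\Bigl(\frac1s-D\Bigr)
=-\frac1{c_*}\sum_\gamma\sum_{j\in\gamma}\phi_j\sigma_j
+O\Bigl(\sum_im_i\bar\phi_i\Bigr),
\end{equation}
where $\gamma$ runs over our division into rows with loads between
$c\epsilon$ and~$\epsilon$.

Any consecutive part of a row is itself a row. Summation by parts and
Eq.~\eref{rowbound} show that
\begin{equation}
\Bigl|\sum_{j\in\gamma}\phi_j\sigma_j\Bigr|\lesssim
L^2\Bigl(\min_{j\in\gamma}|\phi_j|+\sum_j|\phi_{j+1}-\phi_j|\Bigr).
\end{equation}
The minimum is $O(\sum_{j\in\gamma}m_j\bar\phi_j)$, because the load of
$\gamma$ is bounded below. By Poincar\'e's inequality, each difference is at
most a constant times the integral of $|\nabla\phi|$ over a disk of bounded
radius in $A$ containing the two cells. Each calm cell occurs six times in
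all, so
\begin{equation}
\biggl|\int_A\phi\,\Bigl(\frac1s-D\Bigr)\biggr|\lesssim
L^2\int_A|\nabla\phi|+L^2\int|\phi|\>\d\nu,
\label{almost}
\end{equation}
where $\nu$ is the measure that spreads mass $m_i$ uniformly over
$V_i\cap A$.

To finish we use an inequality of Meyers and Ziemer~\cite{MZ}. If an
absolutely continuous measure $\nu$ on the plane gives mass at most $Mt$ to
every disk of radius~$t$, for all $t>0$, then
$\int|\phi|\,\d\nu\le CM\int|\nabla\phi|$ for all compactly supported
$\phi\in W^{1,1}$, with $C$ an absolute constant. By Eq.~\eref{local} and
the lower bound on cell areas, our measure qualifies with $M\lesssim L^3$.

A function of mean zero on a Lipschitz region has a compactly supported
extension with $\int|\nabla\phi|\lesssim\int_A|\nabla\phi|$, and the
constant is unaffected by magnification. The right-hand side of
Eq.~\eref{almost} is thus $O(L^5\int_A|\nabla\phi|)$. Returning to the
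original units multiplies the constant by~$\sqrt p$, and part~(i) of the
theorem is proved.

For part~(ii), take $\phi=\max[0,1-\dist(y,G)]$ in the magnified units.
Because $G$ is convex, $\int|\nabla\phi|$ and the number of cells within a
bounded distance of $\partial G$ are both $O(1+\operatorname{diam}G)$. Up to
errors of this size, $\int_A\phi/s=|X\cap G|$ and
$\int_A\phi D=\int_{G\cap A}D$. Equation~\eref{count} follows.

\section{Districts and cartograms}

We now derive part~(iii) from part~(i) by a marriage argument, in the spirit
of Laczkovich's work on uniformly spread sets~\cite{Lacz}. We continue to
use magnified units. Let $t$ be a large constant times~$L^5$. Choose a
maximal set of points of $A$ at mutual distances at least~$t$, and call
their Voronoi cells in $A$ \defn{blocks}. Each block has diameter at
most~$2t$. It contains an area $\gtrsim t^2$ that is at least $t/4$ from
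every other block, namely the part of $A$ within $t/4$ of its center.

Given a nonempty set $Y$ of facilities, let $P$ be the union of the blocks
that meet their cells, and let $\phi=\max[0,1-\dist(y,P)/t]$. Let $P'$ be
the union of the other blocks on which $\phi$ does not vanish identically.
We have $\phi\le\frac34$ on a fixed fraction of each of these blocks, and
$\int_A|\nabla\phi|\le|P'|/t$. Part~(i) gives
\begin{equation}
|Y|\le\int_A\frac\phi s\le\int_{P\cup P'}D-c|P'|+\frac{CL^5}{t}|P'|
\le\int_{P\cup P'}D.
\end{equation}
All of $P\cup P'$ lies within $6t$ of~$Y$. So for every $Y$, the disks of
radius $6t$ about its facilities together cover a $D$-mass of at
least~$|Y|$.

The disks about all $p$ facilities cut $A$ into finitely many sets. By the
supply-and-demand form of Hall's marriage theorem, these sets can be shared
out so that every facility receives unit mass from its own disk. As the
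total mass is~$p$, the shares exhaust $A$ up to a null set, which we assign
to the nearest facilities. This proves part~(iii).

Bunge conjectured that suitable map projections would turn the optimal
pattern for a non-uniform population into a regular one~\cite{Bunge}, and
Ref.~\cite{GN} offered numerical evidence in favor of cartograms that
equalize~$\rho^{2/3}$. There is an obstacle to the literal statement. As
Gersho observed~\cite{Gersho}, a smooth projection that preserves the shapes
of the hexagons must be conformal, which requires $\log\rho$ to be harmonic.
The theorem shows that the conjecture nonetheless holds for the
\emph{positions} of the facilities, up to a logarithmic tolerance.

Return to the original units, and let $\Pi$ be any cartogram. By this we
mean a Lipschitz map of the plane, one-to-one on~$A$, such that the area of
the image of each measurable subset of $A$ is proportional to the integral
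of $\rho^{2/(2+\alpha)}$ over it. Lay on the cartogram any triangular
lattice whose hexagons have area $|\Pi(A)|/p$. Each image $\Pi(A_i)$ then
has the area of one hexagon.

The areas of overlap between these images and the hexagons, in units of the
hexagon area, form a fractional matching. It saturates every facility and
every hexagon contained in~$\Pi(A)$. Since the bipartite matching polytope
has integer vertices, there is an ordinary matching that does the same and
uses only overlapping pairs. With Eq.~\eref{district} we conclude that
\emph{the projected facilities can be assigned distinct lattice sites, each
within $O(\log^5p)$ lattice spacings, in such a way that every site whose
hexagon lies inside the cartogram is used.} Here the constant also depends
on~$\Pi$.

\section{Conclusions}

We have bounded the error in the two-thirds law for optimal facility
location, and in its analog for any positive power of the distance. In a
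convex province of fixed size the error is $O(\sqrt p\,\log^5p)$ facilities.
The law becomes accurate in any disk centered in the region whose radius is
much more than $\log^5p$ facility spacings. In transport distance, the rate
of convergence is $p^{-1/2}$ up to a logarithmic factor, which is the
fastest possible for any placement of $p$ points. On a cartogram, the
facilities are correspondingly close to a perfect lattice.

We do not claim that the fifth power of the logarithm is optimal, and we do
not know whether the logarithm can be removed altogether. Our argument
concerns exact optima for smooth positive densities. It also depends on the
optimality of hexagons, so an extension to three dimensions along these
lines would first require knowing the optimal pattern there.

\begin{thebibliography}{99}

\bibitem{GN} M. T. Gastner and M. E. J. Newman, Optimal design of spatial
distribution networks, Phys. Rev. E \textbf{74}, 016117 (2006).

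\bibitem{GZ} S. M. Gusein-Zade, Geogr. Anal. \textbf{14}, 246 (1982).

\bibitem{Bunge} W. Bunge, \textit{Patterns of Location} (Michigan
Inter-University Community of Mathematical Geographers, 1964).

\bibitem{FT} L. Fejes T\'oth, \textit{Lagerungen in der Ebene, auf der Kugel
und im Raum}, 2nd ed. (Springer, Berlin, 1972).

\bibitem{Zador} P. L. Zador, IEEE Trans. Inf. Theory \textbf{28}, 139
(1982).

\bibitem{Bucklew} J. A. Bucklew, IEEE Trans. Inf. Theory \textbf{30}, 341
(1984).

\bibitem{GL} S. Graf and H. Luschgy, \textit{Foundations of Quantization for
Probability Distributions} (Springer, Berlin, 2000).

\bibitem{BJR} G. Bouchitt\'e, C. Jimenez, and M. Rajesh, C. R. Math.
\textbf{335}, 853 (2002).

\bibitem{Gruber04} P. M. Gruber, Adv. Math. \textbf{186}, 456 (2004).

\bibitem{GLP} S. Graf, H. Luschgy, and G. Pag\`es, Ann. Probab. \textbf{40},
1795 (2012).

\bibitem{GFT} G. Fejes T\'oth, Studia Sci. Math. Hungar. \textbf{38}, 209
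(2001).

\bibitem{Gruber01} P. M. Gruber, Geom. Dedicata \textbf{84}, 271 (2001).

\bibitem{BPT} D. P. Bourne, M. A. Peletier, and F. Theil, Commun. Math.
Phys. \textbf{329}, 117 (2014).

\bibitem{BC} D. P. Bourne and R. Cristoferi, Asymptotic optimality of the
triangular lattice for a class of optimal location problems,
arXiv:2012.12129.

\bibitem{TCL} J. E. Tisdell, R. Choksi, and X. Y. Lu, On the number of
defects in optimal quantizers on closed surfaces: the hexagonal torus,
arXiv:2503.22680.

\bibitem{AI} A. D. Ayd{\i}n and M. Iacobelli, Local crystallization in
three-dimensional quantization, arXiv:2610.28547.

\bibitem{MSZ} S. M\"uller, L. Scardia, and C. I. Zeppieri, Indiana Univ.
Math. J. \textbf{63}, 1365 (2014).

\bibitem{HL} J. P. Hirth and J. Lothe, \textit{Theory of Dislocations}, 2nd
ed. (Wiley, New York, 1982).

\bibitem{ACO} G. Alberti, R. Choksi, and F. Otto, J. Am. Math. Soc.
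\textbf{22}, 569 (2009).

\bibitem{MZ} N. G. Meyers and W. P. Ziemer, Am. J. Math. \textbf{99}, 1345
(1977).

\bibitem{Lacz} M. Laczkovich, J. London Math. Soc. (2) \textbf{46}, 39
(1992).

\bibitem{Gersho} A. Gersho, IEEE Trans. Inf. Theory \textbf{25}, 373 (1979).

\end{thebibliography}

\end{document}
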